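\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Vacuum formation for smooth Euler flows]{Finite-time vacuum formation for smooth solutions to the 3D compressible Euler equations with a convex pressure law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the barotropic compressible Euler equations. In one space dimension, convexity of the pressure law keeps the density of a smooth solution away from zero on bounded time intervals. We prove that this fails in three dimensions. We construct a strictly increasing, strictly convex pressure law, smooth for positive density, and a compactly supported $C^\infty$ perturbation of a constant state, such that the solution remains smooth until its density vanishes at a single point in finite time. The density and velocity stay bounded and continuous, the vorticity is zero, and no shock forms beforehand. The pressure law is not a power law, but it has a prescribed adiabatic exponent outside a sequence of short density intervals.
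\end{abstract}

\maketitle

\section{Introduction}

The compressible Euler equations form a symmetric hyperbolic system as long as the density is positive. A smooth solution can therefore break down in two ways: its $C^1$ norm can become unbounded, or its density can reach zero. The first possibility is realized by shocks and implosions. The second is excluded in one space dimension by a maximum principle, valid for every convex pressure law. To our knowledge, it has remained open whether a three-dimensional $C^\infty$ solution, with density initially bounded from below, can create a vacuum at its first singular time. In this article we show that it can, for a suitable convex pressure law.

The proof has to overcome three difficulties. First, the expansion rate must become infinite along a particle path. Focusing of sound waves can produce large expansion rates, but $C^\infty$ data carry almost nothing at short wavelengths, so the flow itself has to generate the waves. Second, a focused wave acts only for an instant and leaves no lasting change in the density. Third, the process has to be repeated infinitely often without producing a shock anywhere.

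\subsection{The equations and the equation of state}
The barotropic Euler equations for the density $\rho$ and the velocity $u$ on $\R^3$ are
\begin{equation}\label{E:EULER}
\pa_t\rho+\dv(\rho u)=0,\qquad \rho(\pa_tu+u\cdot\nabla u)+\nabla p(\rho)=0 .
\end{equation}
We call the pressure law \emph{admissible} if $p\in C^1([0,\infty))\cap C^\infty((0,\infty))$ and
\[
p(0)=p'(0)=0,\qquad p'(\rho)>0,\quad p''(\rho)>0\quad\text{for }\rho>0 .
\]
Put $\sigma=\log\rho$, $c(\sigma)=\sqrt{p'(e^\sigma)}$ and $D=\pa_t+u\cdot\nabla$. Where $\rho>0$, the system \eqref{E:EULER} is equivalent to the following system for $W=(\sigma,u)$:
\begin{equation}\label{E:SYS}
D\sigma+\dv u=0,\qquad Du+c(\sigma)^2\nabla\sigma=0 .
\end{equation}
It is symmetrized by $\operatorname{diag}(c^2,1,1,1)$. A \emph{sound law} is a smooth function $c:\R\to(0,\infty)$ with $c'>0$. Admissible pressure laws correspond to the sound laws that tend to $0$ at $-\infty$.

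\subsection{Radial flows}
A \emph{flow} on $[0,T]$ is a sound law $c$ together with a smooth radial solution $W$ of \eqref{E:SYS} on $[0,T]\times\R^3$ that vanishes outside a compact set. We write $r=|x|$ and $u=v(t,r)x/r$, and we extend $\sigma$ evenly and $v$ oddly to $r\in\R$. We set
\begin{equation}\label{E:AB}
\begin{gathered}
\theta=\dv u=-D\sigma,\qquad \pa_\pm=\pa_t+(v\pm c)\pa_r,\\
A=-\pa_+\sigma=\theta-c\sigma_r,\qquad B=-\pa_-\sigma=\theta+c\sigma_r .
\end{gathered}
\end{equation}
The integral curves of $\pa_-$ are the \emph{incoming characteristics}. The level and sublevel sets of $\sigma$ in $[0,T]\times\R^3$ are denoted by
\[
\Lambda(\lambda)=\{\sigma=\lambda\},\qquad \Omega(\lambda)=\{\sigma\le\lambda\}.
\]
We also regard them as subsets of the half-plane $\{r\ge0\}$. If $\lambda<\min\sigma(0,\cdot)$, they are compact and do not meet $\{t=0\}$.

\subsection{Notation}
The symbol $\pa$ stands for derivatives in both time and space, and $\theta_-=\max(-\theta,0)$. For functions depending on a small parameter $\e$, the notation $f=O_\e(b)$ means that $|(\e\pa)^kf|\le C_kb$ pointwise for every $k\ge0$, with $C_k$ independent of $\e$. Throughout, $\gamma>1$ is fixed and $a=(\gamma-1)/2$.

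\subsection{Main result}

\begin{theorem}[\textbf{Vacuum formation from smooth data}]\label{T:MAIN}
Let $\gamma>1$, $m\in\mathbb N$ and $\nu\in(0,1)$. There exist an admissible pressure law $p$, a time $T>0$, and radial initial data with
\[
\rho_0>0,\qquad(\rho_0-1,u_0)\in C_c^\infty(\R^3),\qquad \|(\rho_0-1,u_0)\|_{H^m}\le\nu,
\]
such that the following statements hold.
\begin{enumerate}
\item The solution $(\rho,u)$ of \eqref{E:EULER} is continuous on $[0,T]\times\R^3$. Away from the single point $(T,0)$, it is $C^\infty$ and $\rho>0$. Moreover,
\[
\rho(T,0)=0 .
\]
\item We have $\rho\le1+\nu$, $|u|\le\nu$, and
$\displaystyle\int_0^T\|(\dv u)_-(t)\|_{L^\infty}\,dt\le\nu$.
\item We have $p'(\rho)=\rho^{\gamma-1}$ for $\rho\ge1$. The identity $\rho p''=(\gamma-1)p'$ holds outside a sequence of intervals in $(0,1)$, accumulating only at $0$, whose total measure with respect to $d\rho/\rho$ is at most $\nu$.
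\end{enumerate}
\end{theorem}

\begin{remark}[\textbf{Nature of the singularity}]
Part (1) gives $\int_0^t\dv u(t',0)\,dt'\to+\infty$ as $t\to T$, while by part (2) the total compression is small. The flow is irrotational and its density is bounded. The singularity is thus different from a shock, an implosion, or a blowup of vorticity. Nothing of this kind occurs in plane symmetry; see Sect.~\ref{S:PLANAR}.
\end{remark}

\begin{remark}[\textbf{Scope of the result}]
The pressure law is constructed together with the solution and depends on $\nu$ and $m$. On the exceptional intervals we have no upper bound for $\rho p''/p'$, and the sound speed may decay faster than any power of $\rho$. The theorem shows that hyperbolicity and convexity imply no lower bound for the density in three dimensions. It does not decide whether smooth vacuum formation occurs for the exact power law $p=\rho^\gamma$.
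\end{remark}

\subsection{Methodology and outline of the paper}
We fix the initial data once and modify the sound law at lower and lower densities. Each round of the iteration has three steps.

Step 1, in Sect.~\ref{S:PULSE}, generates a short wave. Suppose that an incoming characteristic is tangent to a level set $\{\sigma=\lambda\}$. We add $\e^{3/2}\psi'((\sigma-\lambda)/\e)$ to $c^2$, which preserves convexity for small $\e$. Near the tangency, characteristics remain in the affected layer for a time of order $\e^{1/2}$ instead of $\e$. They pick up a pulse of width $\e$ and amplitude $\e^2$. In three dimensions this pulse focuses to amplitude $\e$, so it changes the gradient of the solution by an amount of order one. Its profile is a fractional derivative of $\psi$ and can be prescribed to any accuracy. We choose it so that it multiplies the expansion rate at the origin by $100$ and contains a new tangency.

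Step 2, in Sect.~\ref{S:DROP}, makes the gain last. We let the sound speed fall steeply just below the density attained at the focus. Particles that pass this density then move almost freely, so the fast expansion persists and the density decreases by a fixed factor.

Step 3, in Sect.~\ref{S:RECOVERY}, closes the induction. The small sound speed delays the characteristics that are about to reach the origin. One of them passes through the new tangency and arrives only after the density has decreased, and it carries the next pulse. The durations of the rounds decay geometrically.

Sect.~\ref{S:TECH} collects some lemmas, and Sect.~\ref{S:IND} states the inductive assumptions and starts the iteration. We pass to the limit in Sect.~\ref{S:PROOF}.

\subsection{History of prior results}
The vacuum state in one-dimensional gas dynamics was studied by Liu and Smoller \cite{LS} and by Lin \cite{Lin}. Time-dependent lower bounds for the density of classical solutions were proved by Chen, Pan and Zhu \cite{CPZ}, and the optimal bound by Chen \cite{Chen}. See also \cite{Zheng} for general pressure laws. Lower bounds for a class of expanding radial flows were obtained in \cite{CCW}.

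Discontinuous data can open a vacuum immediately; see \cite{JL} for the multi-dimensional problem. For the non-isentropic equations, a point vacuum appears behind Guderley's reflected shock; see the discussion in \cite{CCSV}. For the formation of shocks and implosions from smooth data we refer to \cite{CM} and \cite{MRRS}.

The closest earlier work is that of Jenssen and Johnson \cite{JJ}. For polytropic gases in three dimensions with $\gamma$ larger than about $8.72$, they found radial self-similar flows whose density vanishes at the origin at the time of collapse. These flows are constructed as continuous solutions, they are unbounded at spatial infinity, and the existence of the underlying orbits is verified numerically. Our solutions are $C^\infty$, constant outside a ball, and not self-similar. On the other hand, \cite{JJ} treats exact power laws.

Several general ideas used below have precedents. Adapting the nonlinearity, within a natural class, to a desired blowup was used by Tao \cite{Tao} for defocusing wave systems. Building a singularity from successive, widely separated scales is the strategy of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} for incompressible flow. The analysis of focusing spherical pulses through a one-dimensional system appears in the work of Carles and Rauch \cite{CR}. Our proof does not use results from these papers.

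\section{Technical Lemmas}\label{S:TECH}

\subsection{Symmetric hyperbolic systems}\label{SS:SYM}
We use the following standard facts about quasilinear symmetric hyperbolic systems on $\R^3$ with smooth coefficients \cite{Kato,Majda}. Data in $H^n$, $n\ge3$, launch a unique local solution. It persists, with the regularity of its data, as long as its gradient is bounded and its values stay in a compact subset of the state space. Existence on a compact time interval is stable under perturbations of the data and of parameters in the coefficients, and the solution depends continuously on both. Finally, disturbances propagate with finite speed. For \eqref{E:SYS}, two smooth solutions that agree on the base of a backward cone of speed at least $\sup(|u|+c)$ agree in the cone.

We need the following local version.

\begin{lemma}[\textbf{Perturbation of a solution with zero speeds}]\label{L:STAB}
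Let $K\subset\R^3$ be compact, let $s_1:K\to[0,\infty)$ be continuous, and let $\cK=\{(s,y):y\in K,\ 0\le s\le s_1(y)\}$. Consider a system
\[
\cA^0\pa_sV+\sum_{j=1}^3\cA^j\pa_{y_j}V=\mathcal F,
\]
where $\mathcal F$ and the symmetric matrices $\cA^0,\dots,\cA^3$ are smooth functions of $(\eta,s,y,V)$. Suppose that for $\eta=0$ there is a smooth solution $V^0$ near $\cK$ along which $\cA^0>0$ and $\cA^1=\cA^2=\cA^3=0$. Let $\eta\to0$, and let the data on $\{s=0\}$ tend to $V^0(0,\cdot)$ in $C^\infty$ on a fixed neighborhood of $K$. Then the solutions eventually exist on a fixed neighborhood of $\cK$ in $\{s\ge0\}$, and they tend to $V^0$ in $C^\infty$ there.
\end{lemma}

\begin{proof}
Given $y_0\in K$, choose $s_2>s_1(y_0)$ and a small ball $U$ about $y_0$ such that $V^0$ is defined on $[0,s_2]\times U$. In the equation for $V-V^0$, multiply the data, the matrices $\cA^1,\cA^2,\cA^3$ and the undifferentiated terms by a cutoff supported in $U$ and equal to $1$ near $y_0$. Use the same cutoff to interpolate $\cA^0$ with the identity. For $\eta=0$ and zero data, the resulting problem on $\R^3$ has the zero solution. Hence the perturbed solutions exist on $[0,s_2]$ and tend to zero. Their propagation speeds also tend to zero. The local solutions obtained in this way therefore agree on the overlaps of slightly smaller cylinders, finitely many of which cover $\cK$.
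\end{proof}

\subsection{Linear sound waves}
For $F\in C^\infty(\R)$ and $(S,X)\in\R\times\R^3$, define
\begin{equation}\label{E:PLANE}
\cW[F](S,X)=\frac1{4\pi}\int_{\mathbb S^2}F(S+\omega\cdot X)\,(1,-\omega)\,d\omega .
\end{equation}
This is a radial solution of the acoustic system
\begin{equation}\label{E:ACOUSTIC}
\pa_S\sigma+\dv u=0,\qquad\pa_Su+\nabla\sigma=0 .
\end{equation}
With $R=|X|$, its first component is the mean of $F$ over $[S-R,S+R]$. Formula \eqref{E:PLANE} shows that $\|\cW[F]\|_{C^k}\le C_k\|F\|_{C^k}$. It also shows that, for compactly supported $F$, all derivatives of $\cW[F]$ tend to zero as $|S|+|X|\to\infty$. For $F(S)=-S$ we have $\cW[F]=(-S,X/3)$.

\subsection{Half-order integration}

\begin{lemma}[\textbf{Attainable profiles}]\label{L:ABEL}
Fix a sign and put $\mathcal I\psi(s)=\int_\R\psi''(s\pm y^2)\,dy$. Every $g\in C_c^\infty(\R)$ is a limit, uniformly with two derivatives, of functions $\mathcal I\psi$ with $\psi\in C_c^\infty(\R)$.
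\end{lemma}

\begin{proof}
We have $\mathcal I\psi(s)=\int_0^\infty\psi''(s\pm y)y^{-1/2}dy$. Thus $\mathcal I$ is continuous from the Schwartz class to $C^2_b(\R)$, and it is the Fourier multiplier $-\sqrt\pi|\xi|^{3/2}e^{\pm i\pi\operatorname{sgn}\xi/4}$. Approximate $g$ in $C_b^2$ by a function whose Fourier transform lies in $C_c^\infty(\R\setminus\{0\})$. Such a function equals $\mathcal I\psi$ for a Schwartz function $\psi$. Now cut off $\psi$ and take real parts.
\end{proof}

\section{Inductive Assumptions and the First Stage}\label{S:IND}

\subsection{Resonant levels}

\begin{definition}[\textbf{Resonance}]
A level $\lambda<\min\sigma(0,\cdot)$ of a flow is \emph{resonant}, with \emph{resonance point} $Q$, if the following conditions hold in the half-plane $\{r\ge0\}$.
\begin{enumerate}
\item[(R1)] $A$ and $B$ have no common zero on $\Lambda(\lambda)$, and $\pa_+A\ne0$ at every zero of $A$ on $\Lambda(\lambda)$.
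\item[(R2)] $Q$ is the only zero of $B$ on $\Lambda(\lambda)$. It lies in $\{t<T\}$, and $\pa_-B(Q)\ne0$.
\end{enumerate}
\end{definition}

Since $A=B$ on the axis $\{r=0\}$, none of these zeros lies on the axis. Conditions (R1) and (R2) involve only the function $\sigma$ and the vector fields $\pa_\pm$. They are unaffected by rescaling the coordinates or by an affine change of $\sigma$. They are also stable, in the following sense.

\begin{lemma}[\textbf{Persistence of resonance}]\label{L:PERSIST}
Suppose that {\rm(R1)} and {\rm(R2)} hold within a compact region $\mathcal D$, with $Q$ in its interior. Let $\sigma_n\to\sigma$ in $C^2(\mathcal D)$ and $\pa_\pm^n\to\pa_\pm$ in $C^1(\mathcal D)$. Let $\Gamma_n$ be integral curves of $\pa^n_-$ whose distance to $Q$ tends to zero. Then for large $n$ there are points $Q_n\in\Gamma_n$, with $Q_n\to Q$, such that {\rm(R1)} and {\rm(R2)} hold within $\mathcal D$ for the level $\sigma_n(Q_n)$ of $\sigma_n$ and the point $Q_n$.
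\end{lemma}

\begin{proof}
The functions $A_n,B_n$ converge in $C^1$. Since $\pa_-B(Q)\neq0$, the function $B_n$ has a zero $Q_n\to Q$ on $\Gamma_n$. At $Q$ we have $\pa_-\sigma=0$, $\pa_+\sigma\ne0$ and $\pa_-B\ne0$, so the map $(\sigma,B)$ has an invertible differential. Hence $(\sigma_n,B_n)$ is injective on a fixed neighborhood of $Q$ for large $n$. The remaining requirements follow by compactness.
\end{proof}

\subsection{Safe points}
At a point where $\theta>0$, we define
\begin{equation}\label{E:STRAIN}
b_1=v_r-\frac{c^2\sigma_r^2}{\theta},\qquad b_2=\frac vr,\qquad J(s)=(1+sb_1)(1+sb_2)^2 .
\end{equation}
We will see that $J(s)$ is the factor by which a fluid element expands in time $s$ if the pressure is switched off along the level set through the point.

\begin{definition}[\textbf{Safety}]
A point $(t,x)$ with $t\le T$ is \emph{$T$-safe} if $\theta>0$ there and
\begin{equation}\label{E:SAFE}
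1+sb_1>0,\qquad1+sb_2>0,\qquad J'(s)>0\qquad\text{for }0\le s\le T-t .
\end{equation}
\end{definition}

This is an open condition on $t$, $T$ and the values of $c$ and $\nabla W$ at the point. Indeed, on the positive $x_1$-axis we have $v_r=\pa_1u_1$ and $v/r=\pa_2u_2$. Moreover,
\begin{equation}\label{E:JPRIME}
J'(0)=b_1+2b_2=\theta-\frac{c^2\sigma_r^2}{\theta}=\frac{AB}\theta\le\theta .
\end{equation}
Hence $A,B>0$ at a safe point. If all points of a level set are safe, then every particle path and every characteristic crosses it at most once, with $\sigma$ decreasing.

\subsection{Inductive assumptions}

\begin{definition}[\textbf{Stages}]
A \emph{stage} is a flow on $[0,T]$ together with a time $t_*\in(0,T)$ such that, with $\sigma_*=\sigma(t_*,0)$ and $\theta_*=\theta(t_*,0)$, the following hold.
\begin{enumerate}
\item[(S1)] The incoming characteristic that ends at $(t_*,0)$ passes through the resonance point of a resonant level $\lambda>\sigma_*$.
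\item[(S2)] Every point of $\Lambda(\sigma_*)$ is $T$-safe and satisfies $\theta<2\theta_*$ and $t>t_*-(T-t_*)$.
\item[(S3)] The \emph{parameter} $\delta=\theta_*(T-t_*)$ satisfies $0<\delta\le10^{-5}$.
\end{enumerate}
\end{definition}

\subsection{The model wave}
Fix a smooth odd function $H$ such that
\[
s\le H(s)\le100s\ \ (s\ge0),\quad H(s)=100s\ \ (0\le s\le1),\quad H(s)=s\ \ (s\ge1.01),
\]
and such that $H'<0$ at every point of $[1,1.01]$ where $10\le H\le90$. Put $g_0(s)=s-H(s)\in C_c^\infty(\R)$. The \emph{model wave} is
\[
(\hat\sigma,\hat u)=\cW[-H]=(-S,X/3)+\cW[g_0].
\]

\begin{lemma}[\textbf{Properties of the model wave}]\label{L:MODEL}\
\begin{enumerate}
\item We have $\hat\sigma\ge-S$ for $S\le0$, and $\hat\sigma=-S$ for $R\ge|S|+2$.
\item The zero set of $\hat\sigma$ is $\{S=0\}$. On this set $\nabla\hat\sigma=0$ and $1\le\dv\hat u\le100$, and the eigenvalues of $\nabla\hat u$ lie in $[-100,100]$. Also $\dv\hat u(0,0)=100$.
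\item For some $\ell\in(49,52)$, the level $\ell$ of $\hat\sigma$ satisfies {\rm(R1)} and {\rm(R2)} in the whole half-plane $\{R\ge0\}$, with $\pa_\pm=\pa_S\pm\pa_R$. The resonance point lies on $\{S+R=0,\ -1<S<0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $g_0$ is odd, nonnegative on $(-\infty,0]$, and supported in $[-2,2]$. Since $\hat\sigma$ is odd in $S$, it vanishes exactly on $\{S=0\}$. There $\dv\hat u=-\pa_S\hat\sigma=H(R)/R\in[1,100]$. Integration in $R$ gives $\hat v/R\in[1/3,100/3]$, and $\hat v_R=\dv\hat u-2\hat v/R$. This proves (2).

For $s\in[1,1.01]$, the mean of $H$ over $[0,s]$ lies in $(49,52)$. Hence there is $s_2\in(1,1.01)$ at which $H$ equals this mean. Let $\ell=H(s_2)$. The equation $H=\ell$ has exactly three roots, $s_1=\ell/100$, $s_2$ and $s_3=\ell$, and all are simple. The function $I(s)=\int_0^s(H-\ell)$ decreases on $(-\infty,s_1]$, increases on $[s_1,s_2]$, and decreases on $[s_2,s_3]$. It satisfies
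\begin{equation}\label{E:AREAS}
I(0)=I(s_2)=0,\qquad I(s_3)\le-\tfrac12(\ell-1.01)^2<-\tfrac{\ell^2}{200}=I(s_1).
\end{equation}

Put $\xi=R-S$ and $\zeta=-R-S$. Then $\hat\sigma$ is the mean of $H$ over $[\zeta,\xi]$, and $\pa_-=-2\pa_\xi$, $\pa_+=-2\pa_\zeta$. Therefore
\[
RB=H(\xi)-\hat\sigma,\qquad RA=\hat\sigma-H(\zeta).
\]
At the points of $\{\hat\sigma=\ell\}$ on the axis, $A=B=H'(s_i)\ne0$. Off the axis, this level set is $\{I(\zeta)=I(\xi),\ \zeta<\xi\}$. If $A=0$ at one of its points, then $H(\zeta)=\ell$ and $R\,\pa_+A=2H'(\zeta)\ne0$. If $B=0$, then $\xi\in\{s_1,s_2,s_3\}$. By \eqref{E:AREAS}, the only possibility is $(\xi,\zeta)=(s_2,0)$. At that point $RA=\ell\ne0$ and $R\,\pa_-B=-2H'(s_2)\ne0$. This proves (3).
\end{proof}

\subsection{The first stage}

\begin{lemma}[\textbf{Existence of a small stage}]\label{L:FIRST}
There are stages on $[0,101]$, with sound law $c=e^{a\sigma}$, for which $W$ is supported in a fixed compact set and is arbitrarily small in $C^\infty$.
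\end{lemma}

\begin{proof}
Let $\chi$ be smooth with $0\le\chi\le1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For large $M$ and $R_0$, let $(\bar\sigma,\bar u)$ solve \eqref{E:ACOUSTIC} on $-100\le S\le1$ with
\[
\bar\sigma(0,X)=-M\chi(R/R_0),\qquad\bar u(0,X)=\chi\big(R/(3R_0)\big)\,\hat u(0,X).
\]
The function $\dv\bar u(0,\cdot)$ is bounded independently of $M$ and $R_0$. By Kirchhoff's formula, $|\bar\sigma|\le C_1$ for $R\ge2R_0+100$, with an absolute constant $C_1$. Fix $M=C_1+100$.

For $R\le2R_0+100$, the solution is the sum of the model wave and the solution with data $(-M\chi(R/R_0),0)$. The latter is a fixed smooth function of $(S,X)/R_0$. Thus $\bar\sigma=\hat\sigma-M$ for $R\le200$. For $200\le R\le2R_0+100$, Lemma~\ref{L:MODEL}(1) gives
\begin{equation}\label{E:MIDDLE}
\bar\sigma\ge-M-S-O(R_0^{-1}),\qquad|\pa_S\bar\sigma+1|+|\nabla\bar\sigma|=O(R_0^{-1}).
\end{equation}
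Fix $R_0$ so that these errors are below $1/10$. Then $\bar\sigma\ge-M+99$ at $S=-100$, and the set $\{\bar\sigma\le-M+60\}$ lies in $\{R\le2R_0+100\}$.

Put $t=S+100$, $x=X$, $t_*=100$ and $T=101$. Solve \eqref{E:SYS} with data $\mu(\bar\sigma,\bar u)|_{S=-100}$, where $\mu>0$ is small. The solution exists on $[0,T]$, and $W/\mu\to(\bar\sigma,\bar u)$ in $C^\infty$ as $\mu\to0$. Condition (S1) follows from Lemmas~\ref{L:MODEL}(3) and \ref{L:PERSIST} in $\{R\le200\}$, because \eqref{E:MIDDLE} gives $A,B>0$ on the rest of the level set.

Next, $\theta_*=\mu(100+o(1))$, which gives (S3). On $\Lambda(\sigma_*)$, Lemma~\ref{L:MODEL}(2) and \eqref{E:MIDDLE} give $t>99$, $0<\theta<2\theta_*$, $b_1,b_2=O(\mu)$ and $b_1+2b_2\ge\mu/2$. For small $\mu$ this implies \eqref{E:SAFE}, and hence (S2).
\end{proof}

\section{Estimates for the Resonant Pulse}\label{S:PULSE}

In this section we show that a small change of the sound law at a resonant level produces a prescribed wave at the focus. Given a stage, put $c_*=c(\sigma_*)$ and introduce the rescaled coordinates
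\begin{equation}\label{E:RESCALE}
S=\frac{t-t_*}\e,\qquad X=\frac x{c_*\e}.
\end{equation}
For a profile $g$, let $w_g(t,x)=\e\operatorname{diag}(1,c_*,c_*,c_*)\,\cW[g](S,X)$.

\begin{proposition}[\textbf{Generation of a pulse}]\label{P:PULSE}
Let $(c,W)$ be a stage with resonant level $\lambda$. Given $g\in C_c^\infty(\R)$ and $\nu>0$, there is $\psi\in C_c^\infty(\R)$ such that the following holds for all sufficiently small $\e$. The formula
\begin{equation}\label{E:CTILDE}
\tilde c(\sigma)^2=c(\sigma)^2+\e^{3/2}\psi'\Big(\frac{\sigma-\lambda}\e\Big)
\end{equation}
defines a sound law. The solution $\tilde W$ with this law and with the initial data of $W$ is smooth on $[0,T]\times\R^3$, and there
\begin{equation}\label{E:PULSE}
\big|(\e\pa)^k(\tilde W-W-w_g)\big|\le\nu\e,\qquad k=0,1,2 .
\end{equation}
\end{proposition}

\begin{proof}
We first take an arbitrary $\psi\in C_c^\infty(\R)$, and we choose it in Step 5. Constants may depend on $\psi$ and on the stage. Since $(\tilde c^2)'-(c^2)'=O(\e^{1/2})$ and this difference is supported near $\lambda$, the function $\tilde c$ is a sound law for small $\e$.

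\medskip\noindent
\textbf{Step 1. Reduction of the linearized problem to the line.}
Let $h'=c^2$ and $h_\e(\sigma)=\e^{5/2}\psi((\sigma-\lambda)/\e)$. For radial solutions, the velocity equation with law $\tilde c$ reads $\pa_tu+\nabla(\frac12|u|^2+h+h_\e)=0$. We look for a first correction $w=(\sigma_1,\nabla\varphi)$ to $W$, with zero data, such that
\begin{equation}\label{E:LIN}
D\varphi+c^2\sigma_1+h_\e(\sigma)=0,\qquad D\sigma_1+\nabla\sigma\cdot\nabla\varphi+\Delta\varphi=0 .
\end{equation}
All coefficients here are those of $W$. Eliminating $\sigma_1$ and putting $\Psi=r\varphi$, we obtain
\begin{equation}\label{E:PSI}
c^2\Big(D-\frac vr\Big)c^{-2}\Big(D-\frac vr\Big)\Psi-c^2\Big(\Psi_{rr}+\sigma_r\Psi_r-\frac{\sigma_r}r\Psi\Big)=f,
\end{equation}
where
\begin{equation}\label{E:SOURCE}
f=-c^2rD\big(c^{-2}h_\e(\sigma)\big)=\e^{3/2}r\theta\,\psi'\Big(\frac{\sigma-\lambda}\e\Big)+O_\e(\e^{5/2}).
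\end{equation}
The functions $v/r$ and $\sigma_r/r$ are smooth and even. Hence \eqref{E:PSI} is a strictly hyperbolic equation with smooth coefficients on $[0,T]\times\R$, invariant under $r\mapsto-r$. The source is odd. It is supported in a layer $\{|\sigma-\lambda|\le C\e\}$, which does not meet $\{t=0\}$. The solution $\Psi$ with zero data is therefore odd, and it is supported in a fixed compact set. It yields a smooth radial solution of \eqref{E:LIN} through
\begin{equation}\label{E:PHI}
\varphi(t,x)=\frac{\Psi(t,r)}r=\frac1{4\pi}\int_{\mathbb S^2}\Psi_r(t,\omega\cdot x)\,d\omega .
\end{equation}

Put $Z=\pa_+\Psi$ and $Y=\pa_-\Psi$, so that $Y(t,r)=-Z(t,-r)$. With smooth coefficients $a_i$ independent of $\e$, equation \eqref{E:PSI} becomes
\begin{equation}\label{E:ZY}
\pa_-Z=a_1Z+a_2Y+a_3\Psi+f,\qquad\pa_+Y=a_4Y+a_5Z+a_6\Psi+f .
\end{equation}

\medskip\noindent
\textbf{Step 2. Pointwise bounds.}
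Label the integral curves of $\pa_-$ in $[0,T]\times\R$ by the solution $\alpha$ of $\pa_-\alpha=0$, $\alpha(t_*,r)=r$. Then $\alpha_r$ and $\pa_+\alpha=2c\alpha_r$ lie between positive constants, and $\alpha(Q)=0$.

We have $B(t,-r)=A(t,r)$. Thus the zeros of $\pa_-\sigma$ on $\{\sigma=\lambda\}\subset[0,T]\times\R$ are $Q$ and the mirror images of the zeros of $A$ on $\Lambda(\lambda)$. By (R1) and (R2), at each of them $\pa_-^2\sigma\ne0$ and $d\sigma\ne0$, so there are finitely many. Denote their labels by $\alpha_0=0,\alpha_1,\dots,\alpha_N$. Near the $i$-th point, the Morse lemma with a parameter gives coordinates $(\alpha,\tau)$ in which
\begin{equation}\label{E:MORSE}
\sigma-\lambda=q_i(\alpha)\pm\tau^2,\qquad q_i(\alpha_i)=0,\quad q_i'(\alpha_i)\ne0 .
\end{equation}
In this neighborhood, the curve with label $\alpha$ spends a time at most $C\e(\e+|\alpha-\alpha_i|)^{-1/2}$ in the layer. Elsewhere it crosses the layer transversally, in a total time at most $C\e$.

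Let $Z^0$ solve $\pa_-Z^0=a_1Z^0+f$ with zero data, and let $Y^0$ solve $\pa_+Y^0=a_4Y^0+f$ with zero data. Writing $Z^0$ as an integral in the coordinates $(t,\alpha)$ and differentiating, we find
\begin{equation}\label{E:Z0}
Z^0=O_\e\Big(\e^{5/2}+\e^{5/2}\sum_{i=0}^N(\e+|\alpha-\alpha_i|)^{-1/2}\Big).
\end{equation}
The function $Y^0$ obeys the reflected bound. Since $\pa_+\alpha$ is bounded below, the right side of \eqref{E:Z0} has integral $O(\e^{5/2})$ along each integral curve of $\pa_+$. The same holds for $Y^0$ along integral curves of $\pa_-$. The differences $Z^1=Z-Z^0$ and $Y^1=Y-Y^0$ satisfy
\begin{align*}
\pa_-Z^1&=a_1Z^1+a_2Y^1+a_3\Psi+a_2Y^0,\\
\pa_+Y^1&=a_4Y^1+a_5Z^1+a_6\Psi+a_5Z^0,\\
\pa_-\Psi&=Y^1+Y^0 .
\end{align*}
We commute with powers of $\e\pa_r$, integrate along characteristics, and apply Gronwall's inequality. Recovering time derivatives from the equations, we get
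\begin{equation}\label{E:Z1}
Z^1,\ Y^1=O_\e(\e^{5/2}).
\end{equation}
In particular, $\pa\Psi=O_\e(\e^2)$ everywhere.

Near the axis there is a better bound. Choose $r_0>0$ so that $v-c<0$ for $|r|\le r_0$ and so that the neighborhoods in \eqref{E:MORSE} with $i\ge1$ lie in $\{r<-r_0\}$. A backward integral curve of $\pa_-$ that starts in $\{|r|\le r_0\}$ stays in $\{r\ge-r_0\}$. So for $|r|\le r_0$, only the term $i=0$ occurs in the sum in \eqref{E:Z0}. Put $d=\e+|t-t_*|$. Since $|\alpha(t,0)|$ is comparable to $|t-t_*|$, there is $c_1>0$ such that
\[
\pa\Psi=O_\e(\e^{5/2}d^{-1/2})\qquad\text{for }|r|\le c_1d .
\]

To estimate $\pa\varphi$, we use the integral in \eqref{E:PHI} for $r\le\e$. For $r\ge\e$ we use the quotient, together with $\Psi(t,0)=0$. In both cases, a bound for $\pa\Psi$ on $[-r,r]$ gives the same bound, divided by $r+\e$, for $\pa\varphi$. Combining the two bounds for $\pa\Psi$ with the first equation in \eqref{E:LIN}, we conclude that
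\begin{equation}\label{E:WBOUND}
w=O_\e(\mathfrak e),\qquad\mathfrak e:=\frac{\e^2}{(r+\e)^{1/2}(r+d)^{1/2}}\le\frac{C\e}{(1+|S|+|X|)^{1/2}} .
\end{equation}

\medskip\noindent
\textbf{Step 3. The profile at the focus.}
Let $S$ and $R=r/(c_*\e)$ range over a bounded set. We insert in \eqref{E:SOURCE} a cutoff that equals $1$ near $Q$. The rest of the source contributes $O_\e(\e^{5/2})$ to $Z^0$. Hence, by \eqref{E:Z1},
\[
Z=\e^{3/2}\int_\R k(t,\alpha,\tau)\,\psi'\Big(\frac{q_0(\alpha)\pm\tau^2}\e\Big)d\tau+O_\e(\e^{5/2}).
\]
The smooth function $k$ does not depend on $\e$ or $\psi$. It is the product of the cutoff, $r\theta$, a Jacobian and an integrating factor. At $Q$ we have $r\theta=rA/2\ne0$, so $k_0:=k(t_*,0,0)\ne0$.

Substitute $\tau=\e^{1/2}y$ and note that $\alpha/\e\to c_*(S+R)$. With $\beta=c_*q_0'(0)\ne0$, we find that in $C^\infty_{\rm loc}$
\[
\e^{-2}Z\to G(S+R),\qquad G(s):=k_0\int_\R\psi'(\beta s\pm y^2)\,dy .
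\]
Since $\Psi_r=(Z-Y)/(2c)$ and $Y(t,r)=-Z(t,-r)$, formula \eqref{E:PHI} gives
\[
\e^{-2}\varphi\to\frac1{4\pi c_*}\int_{\mathbb S^2}G(S+\omega\cdot X)\,d\omega .
\]
By \eqref{E:LIN}, it follows that $\e^{-1}(w-w_{g_\psi})\to0$ in $C^\infty_{\rm loc}$ in the variables $(S,X)$, where
\begin{equation}\label{E:GPSI}
g_\psi(s)=-c_*^{-3}G'(s)=-c_*^{-3}k_0\beta\,(\mathcal I\psi)(\beta s).
\end{equation}
The decay estimate \eqref{E:WBOUND} passes to the limit, so $w_{g_\psi}$ also satisfies it. Therefore the convergence is uniform, with all derivatives in $(S,X)$, on the whole slab $0\le t\le T$.

\medskip\noindent
\textbf{Step 4. The nonlinear remainder.}
The function $W^{\rm ap}=W+w$ solves \eqref{E:SYS} with law $\tilde c$ up to an error $E=(E_1,E_2)$, where $E_1=\nabla\varphi\cdot\nabla\sigma_1$ and
\[
E_2=\nabla\Big(\tfrac12|\nabla\varphi|^2+h(\sigma+\sigma_1)-h(\sigma)-c^2\sigma_1+h_\e(\sigma+\sigma_1)-h_\e(\sigma)\Big).
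\]
Since $\sigma_1=O_\e(\e)$, estimate \eqref{E:WBOUND} gives
\begin{equation}\label{E:RESIDUAL}
E=O_\e\big(\e^{-1}\mathfrak e^2+\e^{1/2}\mathfrak e\,\mathbf 1_{\{|\sigma-\lambda|\le C\e\}}\big).
\end{equation}
The first term has $L^2(\R^3)$ norm at most $C\e^3d^{-1/2}$. For the second, note that $r^2\mathfrak e^2\le\e^4$ and that, by (R1), the layer has area $O(\e)$ in the $(t,r)$ plane. Thus the bound in \eqref{E:RESIDUAL} has norm $O(\e^3)$ in $L^1_tL^2_x$.

Write the system with law $\tilde c$ as $\pa_t\tilde W+\sum_j\cA_j(\tilde W)\pa_j\tilde W=0$. On bounded sets, the derivatives of order $k\ge1$ of $\cA_j$ and of $\tilde c^2$ are $O(\e^{1-k})$. Put $z=x/\e$ and $\tilde W=W^{\rm ap}+\e V(t,z)$. Then $V(0)=0$ and
\begin{equation}\label{E:REM}
\pa_tV+\sum_j\big(\e^{-1}\cA_j(W^{\rm ap})+\mathcal G_j\big)\pa_{z_j}V=-\sum_j\mathcal G_j\,\pa_{x_j}W^{\rm ap}-\e^{-1}E,
\end{equation}
where $\mathcal G_j(t,z,V)=\e^{-1}\big(\cA_j(W^{\rm ap}+\e V)-\cA_j(W^{\rm ap})\big)$.

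We have $\pa W^{\rm ap}=O_\e(1)$. Therefore all $z$-derivatives of positive order of $\e^{-1}\cA_j(W^{\rm ap})$ are bounded uniformly in $\e$. For bounded $V$, so are $\mathcal G_j$ and all its derivatives in $(z,V)$, and $\mathcal G_j$ vanishes at $V=0$. As long as $\|V\|_{H^5_z}\le1$, the derivatives $\pa\tilde W$ are uniformly bounded. The same then holds for $\pa_t\mathcal S$ and $\pa_z(\e^{-1}\mathcal S\cA_j(\tilde W))$, where $\mathcal S=\operatorname{diag}(\tilde c(\tilde\sigma)^2,1,1,1)$ is the symmetrizer. The $H^5$ energy estimate for \eqref{E:REM}, with the usual product and commutator inequalities, now gives
\[
\|V(t)\|_{H^5_z}\le C\int_0^t\big(\|V\|_{H^5_z}+\|\e^{-1}E\|_{H^5_z}\big)dt'\le C\int_0^t\|V\|_{H^5_z}\,dt'+C\e^{-5/2}\e^3,
\]
with $C$ independent of $\e$. By continuity, $\tilde W$ exists on $[0,T]$ for small $\e$, and $\|V\|_{H^5_z}\le C\e^{1/2}$. Sobolev's inequality controls the spatial derivatives of $V$. Equation \eqref{E:REM} and the bound $E=O_\e(\e)$ then control those involving $\e\pa_t$. We obtain
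\begin{equation}\label{E:REMBOUND}
|(\e\pa)^k(\tilde W-W-w)|\le C\e^{3/2},\qquad k=0,1,2 .
\end{equation}

\medskip\noindent
\textbf{Step 5. Choice of $\psi$.}
By Lemma~\ref{L:ABEL} and \eqref{E:GPSI}, we can choose $\psi$ so that $|(\e\pa)^k(w_{g_\psi}-w_g)|\le\nu\e/2$ for $k\le2$ and all $\e$. Step 3 and \eqref{E:REMBOUND} then give \eqref{E:PULSE} for small $\e$.
\end{proof}

\section{Lowering the Speed of Sound}\label{S:DROP}

Throughout this section, $(c,W)$ is a flow on $[0,T]$, and $\sigma_*<\min\sigma(0,\cdot)$ is a level all of whose points are $T$-safe. We write $\Lambda=\Lambda(\sigma_*)$, $\Omega=\Omega(\sigma_*)$ and $c_*=c(\sigma_*)$.

\subsection{The pressureless continuation}
Label particles by their initial position $y$, and let $K$ be the compact set of labels that reach $\Lambda$. We extend $W$ slightly beyond time $T$. Since $\theta>0$ on $\Lambda$, the crossing point $P(y)$ is smooth in a neighborhood of $K$. Denote its time coordinate by $\tau(y)$, put $u^\flat(y)=u(P(y))$, and define
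\[
\Phi(s,y)=P(y)+s\,(1,u^\flat(y)),\qquad\cK=\{(s,y):y\in K,\ 0\le s\le T-\tau(y)\}.
\]

\begin{lemma}[\textbf{Free flight}]\label{L:FREE}
The map $\Phi$ is a diffeomorphism near $\cK$, and $\Phi(\cK)=\Omega$. With $b_1,b_2,J$ evaluated at $P(y)$, the formulas
\begin{equation}\label{E:FREE}
u^0\circ\Phi=u^\flat(y),\qquad\sigma^0\circ\Phi=\sigma_*-\log J(s)
\end{equation}
define a smooth solution $W^0$ of \eqref{E:SYS} with $c=0$, which equals $W$ on $\Lambda$. The radial and tangential eigenvalues of $\nabla u^0$ are $b_i/(1+sb_i)$, $i=1,2$. In particular, $\theta^0=\dv u^0=J'/J$ is positive on $\Omega$ and nonincreasing in $s$.
\end{lemma}

\begin{proof}
The vector $(1,u)$ is transversal to $\Lambda$, so $u^0$ is well defined near $\Lambda$ and solves $\pa_tu^0+u^0\cdot\nabla u^0=0$. Since $v^0-v$ vanishes on $\Lambda$, its differential there is a multiple of $d\sigma$. Applying $D$ and using $Dv=-c^2\sigma_r$, we find that the multiple is $-c^2\sigma_r/\theta$. Hence $v^0_r=b_1$ and $v^0/r=b_2$ on $\Lambda$. Free flight for a time $s$ therefore stretches the radial and tangential directions by $1+sb_1$ and $1+sb_2$. By \eqref{E:SAFE}, $\Phi$ is a local diffeomorphism on $\cK$, and the stated formulas hold locally.

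Fix $t$. Consider the map that sends $|y|$ to the signed radial position of a particle that follows $u$ until it reaches $\Lambda$ and then flies freely. This map is $C^1$, since the two motions agree to first order on $\Lambda$. Its derivative is positive, it fixes $0$, and it is the identity for large $|y|$. So it is a bijection of $[0,\infty)$. It agrees with the flow map of $u$ on the labels that have not yet reached $\Lambda$. Hence it sends the other labels onto the time slice of $\Omega$. Thus $\Phi:\cK\to\Omega$ is bijective. By compactness, $\Phi$ is injective near $\cK$.
\end{proof}

\subsection{The smooth continuation}
Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. For small $\kappa,\eta>0$, the function
\begin{equation}\label{E:CSHARP}
c^\sharp(\sigma)=\chi\Big(\frac{\sigma-\sigma_*}\eta\Big)c(\sigma)+\Big(1-\chi\Big(\frac{\sigma-\sigma_*}\eta\Big)\Big)\kappa e^{a\sigma}
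\end{equation}
is a sound law, because $\kappa e^{a\sigma}<c(\sigma)$ on $[\sigma_*-\eta,\sigma_*]$.

\begin{proposition}[\textbf{Passage to almost free flight}]\label{P:DROP}
Let $\kappa\to0$, with $\eta$ sufficiently small depending on $\kappa$. Then the solution $W^\sharp$ with law $c^\sharp$ and with the initial data of $W$ is smooth on $[0,T]\times\R^3$ and has the following properties.
\begin{enumerate}
\item $W^\sharp=W$ outside $\Omega$, while $\sigma^\sharp\le\sigma_*$ and $\theta^\sharp>0$ on $\Omega$.
\item $W^\sharp\to W^0$ uniformly on $\Omega$, and in $C^1$ on compact subsets of $\Omega\setminus\Lambda$.
\item If $(t_*,0)\in\Lambda$ and $t_*<t'\le T$, then the backward incoming characteristic of $W^\sharp$ from $(t',0)$ leaves $\Omega$ at a point that tends to $(t_*,0)$, and it does not return to $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use $(s,y)$ as coordinates on $\Omega$, by means of $\Phi$. The symbol $\nabla$ still denotes the gradient in $x$. On $\Lambda$ we have $ds=-d\sigma/\theta$, so by \eqref{E:JPRIME}
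\begin{equation}\label{E:SPACELIKE}
Ds=1,\qquad Dy=0,\qquad c_*|\nabla s|<1 .
\end{equation}
Fix a compact neighborhood $K'$ of $K$ over which \eqref{E:SPACELIKE} and $\theta^0>0$ still hold at $s=0$.

\medskip\noindent
\textbf{Step 1. The transition layer.}
Fix $\kappa$, and put
\[
s=\eta\check s,\qquad\sigma^\sharp=\sigma_*+\eta\check\sigma,\qquad u^\sharp=u^\flat(y)+\eta\check u .
\]
The function $c^\sharp(\sigma_*+\eta\check\sigma)$ is smooth in $(\eta,\check\sigma)$ up to $\eta=0$. At $\eta=0$ it reduces to a function $\check c(\check\sigma)$ with $\kappa e^{a\sigma_*}\le\check c\le c_*$. Thus \eqref{E:SYS} becomes a symmetric system for $(\check\sigma,\check u)$ that depends smoothly on $\eta$. In it, the $y$-derivatives of the unknowns carry a factor $\eta$. At $\eta=0$ the matrix in front of $\pa_{\check s}$ is positive by \eqref{E:SPACELIKE}, and the system reads
\[
\pa_{\check s}\check\sigma+\nabla s\cdot\pa_{\check s}\check u=-\theta^0,\qquad\pa_{\check s}\check u+\check c^2\,\nabla s\,\pa_{\check s}\check\sigma=0,
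\]
with $\nabla s$ and $\theta^0$ evaluated at $P(y)$. Its solution with zero data exists for all $\check s$ and satisfies
\[
\pa_{\check s}\check\sigma=-\frac{\theta^0}{1-\check c^2|\nabla s|^2}\le-\theta^0 .
\]
Hence $\check\sigma\le-2$ at $\check s=L$, for a constant $L$ independent of $\kappa$ and of $y\in K'$.

By Lemma~\ref{L:STAB}, for small $\eta$ there is a smooth solution $W^\sharp$ on $\{0\le s\le\eta L,\ y\in K'\}$ that equals $W$ at $s=0$. It satisfies $\theta^\sharp=-\pa_{\check s}\check\sigma+O(\eta)>0$. As $\eta\to0$, its restrictions to the surfaces of constant $s\in[0,\eta L]$ tend to $(\sigma_*,u^\flat)$ in $C^\infty$, uniformly in $s$. At $s=\eta L$ we have $\sigma^\sharp<\sigma_*-\eta$.

\medskip\noindent
\textbf{Step 2. The region beyond the layer.}
Where $\sigma^\sharp\le\sigma_*-\eta$, the variable $\varpi=\kappa e^{a\sigma^\sharp}/a$ turns \eqref{E:SYS} into the symmetric system
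\[
D\varpi+a\varpi\dv u^\sharp=0,\qquad Du^\sharp+a\varpi\nabla\varpi=0,
\]
where now $D=\pa_t+u^\sharp\cdot\nabla$. This system does not contain $\kappa$. It has the solution $(0,u^0)$, along which $\cA^0$ is the identity and $\cA^1=\cA^2=\cA^3=0$ in the coordinates $(s,y)$.

If $\kappa\to0$ and $\eta$ is small enough depending on $\kappa$, the data supplied by Step 1 on $\{s=\eta L\}$ tend to $(0,u^\flat)$ in $C^\infty$. We apply Lemma~\ref{L:STAB} after translating $s$ by $\eta L$. It gives a solution near the rest of $\cK$, which tends to $(0,u^0)$ in $C^\infty$. Continue $\sigma^\sharp$ by the equation $D\sigma^\sharp=-\dv u^\sharp$. Then $\sigma^\sharp\to\sigma^0$ in $C^\infty$. We also have $\varpi=\kappa e^{a\sigma^\sharp}/a$, because both sides solve the same linear transport equation with the same data. Since $\theta^\sharp\to\theta^0>0$, the inequality $\sigma^\sharp<\sigma_*-\eta$ persists. So we have solved \eqref{E:SYS} with the law $c^\sharp$.

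Outside $\Omega$ we put $W^\sharp=W$, which is consistent because $c^\sharp=c$ on $[\sigma_*,\infty)$. The three pieces solve the same smooth system and have equal traces on the noncharacteristic surfaces $\{s=0\}$ and $\{s=\eta L\}$. Hence they match to all orders. By uniqueness, they form the solution of the Cauchy problem. This proves (1) and (2).

\medskip\noindent
\textbf{Step 3. The delayed characteristic.}
For $s\ge\eta L$ we have $|v^\sharp-c^\sharp|\le Cr+o(1)$. By Gronwall's inequality, the backward characteristic from $(t',0)$ satisfies $r=o(1)$ until it reaches $\{s=\eta L\}$. The axis meets $\Lambda$ only at $(t_*,0)$, so the point where this happens tends to $(t_*,0)$. In the layer, $\pa_-s$ is bounded below by a positive constant, by \eqref{E:SPACELIKE} and $c^\sharp\le c_*$. So the layer is crossed in time $O(\eta)$. From then on, the curve is a backward characteristic of $W$. It cannot return to $\Omega$, since $B>0$ on $\Lambda$.
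\end{proof}

\section{Recovery of the Inductive Assumptions}\label{S:RECOVERY}

We now combine Props.~\ref{P:PULSE} and \ref{P:DROP}. For a flow on $[0,T]$, set
\[
\mathcal N(W)=\max(\rho-1)+\max|u|+\int_0^T\|\theta_-(t)\|_{L^\infty}\,dt .
\]

\begin{proposition}[\textbf{The inductive step}]\label{P:STEP}
Let $(c,W,T,t_*)$ be a stage with resonant level $\lambda$ and parameter $\delta$, and let $\nu>0$. There is a stage $(c^\sharp,W^\sharp,T^\sharp,t_*^\sharp)$, with the same initial data and the same parameter, that has the following properties.
\begin{enumerate}
\item[(a)] $t_*<t_*^\sharp<T^\sharp<T$ and $T^\sharp-t_*^\sharp\le\frac12(T-t_*)$. Also $\sigma_*^\sharp\le\sigma_*-\delta$ and $\lambda^\sharp<\sigma_*+\nu$.
\item[(b)] $c^\sharp=c$ on $[\lambda+\nu,\infty)$, $c^\sharp\le c+\nu$, and $c^\sharp(\sigma_*-\delta)\le\nu$. The set $\{(\log c^\sharp)'\ne a\}$ is covered by $\{(\log c)'\ne a\}$ and two intervals in $(-\infty,\lambda+\nu)$ of total length at most $\nu$.
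\item[(c)] $\Omega^\sharp(\sigma_*+\nu)\subset\Omega(\sigma_*+2\nu)$. On $\Omega^\sharp(\sigma_*^\sharp)$ we have $|x|<\nu$ and $|u^\sharp|<\nu$.
\item[(d)] $|\rho^\sharp-\rho|\le e^{\sigma_*}+\nu$ and $|u^\sharp-u|\le2\max_{\Omega(\sigma_*)}|u|+\nu$ on $[0,T^\sharp]\times\R^3$.
\item[(e)] $\mathcal N(W^\sharp)\le\mathcal N(W)+\nu$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1. Insertion of the model wave.}
Apply Prop.~\ref{P:PULSE} with $g=\theta_*g_0$, along a sequence of tolerances tending to zero. Each time, choose $\e$ so small that $\e$, $\sup|\tilde c-c|$ and the length of the interval about $\lambda$ that contains $\{\tilde c\ne c\}$ all tend to zero. In Steps 1--3, limits refer to this sequence of flows $(\tilde c,\tilde W)$.

By \eqref{E:PULSE}, $\tilde W-W$ and $\pa(\tilde W-W-w_g)$ tend to zero uniformly. The function $\pa w_g$ is bounded, and it is small where $|S|+|X|$ is large. In particular, $\mathcal N(\tilde W)\to\mathcal N(W)$. Expanding $W$ about $(t_*,0)$, we also find that in the coordinates \eqref{E:RESCALE}
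\begin{equation}\label{E:TOMODEL}
\Big(\frac{\tilde\sigma-\sigma_*}{\e\theta_*},\frac{\tilde u}{\e\theta_*c_*}\Big)\to(\hat\sigma,\hat u)\quad\text{in }C^2_{\rm loc},\qquad\e\tilde\pa_\pm\to\pa_S\pm\pa_R\quad\text{in }C^1_{\rm loc}.
\end{equation}

Put $\tilde\sigma_*=\tilde\sigma(t_*,0)=\sigma_*+o(\e)$. Let $\tilde\Lambda$ and $\tilde\Omega$ be the level and sublevel sets of $\tilde\sigma$ at this value. Every sequence of points of $\tilde\Lambda$, one for each flow, has a convergent subsequence of one of two types.
\begin{itemize}
\item \emph{Outer type:} $|S|+|X|\to\infty$. The points tend to a point of $\Lambda(\sigma_*)$, and the first derivatives of $\tilde W$ tend to those of $W$ at that point.
\item \emph{Inner type:} $(S,X)$ converges. The points tend to $(t_*,0)$, and $\tilde u\to0$. By \eqref{E:TOMODEL} and Lemma~\ref{L:MODEL}(2), the limit has $S=0$. The limiting values of $\tilde\theta$ and of the quantities \eqref{E:STRAIN} satisfy
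\begin{equation}\label{E:INNER}
|b_1|,|b_2|\le100\theta_*,\qquad\theta_*\le b_1+2b_2=\tilde\theta\le100\theta_* .
\end{equation}
\end{itemize}

In the outer case, the limit is $T$-safe by (S2). In the inner case, for $0\le s\le T-t_*=\delta/\theta_*$ we have $|sb_i|\le100\delta<1/2$ and
\[
\frac{J'(s)}{J(s)}\ge b_1+2b_2-2s(b_1^2+2b_2^2)\ge\theta_*(1-6\cdot10^4\delta)>0 .
\]
Safety is an open condition. Hence, eventually, every point of $\tilde\Lambda$ is $T$-safe.

\medskip\noindent
\textbf{Step 2. The new resonance.}
We have $A,B>0$ on $\Lambda(\sigma_*)$. By Step 1, there are fixed numbers $R_1>2$ and $\mu>0$ such that eventually $\tilde A,\tilde B>0$ wherever $|\tilde\sigma-\sigma_*|\le\mu$ and $|S|+|X|\ge R_1$. In the region $|S|+|X|\le R_1$ we use \eqref{E:TOMODEL} and Lemmas~\ref{L:MODEL}(3) and \ref{L:PERSIST}. We conclude that the incoming characteristic of $\tilde W$ ending at $(t_*,0)$ passes through the resonance point $\tilde Q$ of a resonant level
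\[
\tilde\lambda=\sigma_*+\e\theta_*(\ell+o(1))>\tilde\sigma_* .
\]

\medskip\noindent
\textbf{Step 3. The free expansion.}
Let $W^0$ be the pressureless continuation of $\tilde W$ from $\tilde\Lambda$, given by Lemma~\ref{L:FREE}. Put
\[
t_*^\sharp=t_*+\frac\delta{2\theta_*},\qquad\sigma^0_*=\sigma^0(t_*^\sharp,0),\qquad\theta^0_*=\theta^0(t_*^\sharp,0).
\]
At $(t_*,0)$ we have $b_1=b_2\to100\theta_*/3$. Therefore
\begin{equation}\label{E:GAIN}
\tilde\sigma_*-\sigma^0_*\to3\log\Big(1+\frac{50\delta}3\Big)>49\delta,\qquad\theta_*^0\to\frac{100\theta_*}{1+50\delta/3}>99\theta_* .
\end{equation}

Let $\Omega^0=\{\sigma^0\le\sigma^0_*\}$, which is a compact subset of $\tilde\Omega\setminus\tilde\Lambda$. Consider a sequence of points $\Phi(s,y)\in\Omega^0$, and pass to a subsequence along which the crossing points $P(y)$ are of outer or inner type. By \eqref{E:FREE} and the inequality of arithmetic and geometric means,
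\begin{equation}\label{E:AMGM}
\tilde\sigma_*-\sigma^0_*\le\log J(s)\le3\log\Big(1+\frac{s(b_1+2b_2)}3\Big).
\end{equation}
In the outer case, (S2) and \eqref{E:JPRIME} give $s\le2\delta/\theta_*+o(1)$ and $b_1+2b_2\le2\theta_*+o(1)$. The right side of \eqref{E:AMGM} is then at most $4\delta+o(1)$, which contradicts \eqref{E:GAIN}. So the crossing points are of inner type.

It follows that $x\to0$ and $u^0\to0$ at the points $\Phi(s,y)$. Since $\theta^0$ is nonincreasing in $s$, we also have $\theta^0\le100\theta_*+o(1)$ there. Finally, \eqref{E:INNER}--\eqref{E:AMGM} give $s\ge\delta/(2\theta_*)-o(1)$, that is, $t\ge t_*^\sharp-o(1)$. Consequently, far enough along the sequence,
\begin{equation}\label{E:CORE}
|x|<\nu,\qquad|u^0|<\nu,\qquad\theta^0<2\theta^0_*,\qquad t>t_*^\sharp-\delta/\theta^0_*\qquad\text{on }\Omega^0 .
\end{equation}

We now fix one flow $(\tilde c,\tilde W)$ in the sequence. We take it so far out that all the conclusions above hold and all the quantities that tend to zero are small compared with $\nu$, $\delta$ and $\theta_*$. We may also assume that $\max_{\tilde\Omega}|\tilde u|\le\max_{\Omega(\sigma_*)}|u|+\nu/4$.

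\medskip\noindent
\textbf{Step 4. The new stage.}
Apply Prop.~\ref{P:DROP} to $(\tilde c,\tilde W)$ and the level $\tilde\sigma_*$. Limits now refer to $\kappa,\eta\to0$. The values $\sigma_*^\sharp$ and $\theta_*^\sharp$ of $\sigma^\sharp$ and $\theta^\sharp$ at $(t_*^\sharp,0)$ tend to $\sigma_*^0$ and $\theta_*^0$. Define
\[
T^\sharp=t_*^\sharp+\delta/\theta_*^\sharp .
\]
By \eqref{E:GAIN}, $T^\sharp-t_*^\sharp<(T-t_*)/50$, and hence $T^\sharp<T$. Condition (S3) holds with the same $\delta$.

We next verify (S2). By parts (1) and (2) of Prop.~\ref{P:DROP}, the sets $\{\sigma^\sharp\le\sigma_*^\sharp\}$ eventually lie in any given neighborhood of $\Omega^0$. Near $\Omega^0$, we have $W^\sharp\to W^0$ in $C^1$ and $c^\sharp(\sigma^\sharp)\to0$. Hence the strict inequalities \eqref{E:CORE} carry over to $W^\sharp$ on $\Omega^\sharp(\sigma_*^\sharp)$. Moreover, along points tending to $\Phi(s_0,y)\in\Omega^0$, the quantities \eqref{E:STRAIN} for $W^\sharp$ tend to $b_i/(1+s_0b_i)$, with $b_i$ evaluated at $P(y)$. Since
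\[
1+\frac{sb_i}{1+s_0b_i}=\frac{1+(s_0+s)b_i}{1+s_0b_i},
\]
the inequalities \eqref{E:SAFE} for these limits follow from the $T$-safety of $P(y)$. This proves (S2).

We turn to (S1). By Prop.~\ref{P:DROP}(3), the backward incoming characteristic from $(t_*^\sharp,0)$ leaves $\tilde\Omega$ near $(t_*,0)$ and is afterwards a characteristic of $\tilde W$. By Step 2, its distance to $\tilde Q$ tends to zero. Lemma~\ref{L:PERSIST}, applied to the fixed flow $\tilde W$, shows that it passes through the resonance point of a resonant level $\lambda^\sharp\to\tilde\lambda$ of $\tilde W$. On the set $\{\tilde\sigma>\tilde\sigma_*\}=\{\sigma^\sharp>\tilde\sigma_*\}$, the two solutions and their sound speeds coincide. Since $\lambda^\sharp>\tilde\sigma_*>\sigma_*^\sharp$, condition (S1) holds for $W^\sharp$.

It remains to check (a)--(e). Part (a) follows from \eqref{E:GAIN} and $\lambda^\sharp\to\tilde\lambda$, and (b) follows from \eqref{E:CTILDE} and \eqref{E:CSHARP}. The functions $\sigma^\sharp$ and $\tilde\sigma$ have the same sublevel sets at all levels above $\tilde\sigma_*$. Together with \eqref{E:CORE}, this gives (c). Finally, $W^\sharp$ differs from $\tilde W$ only on $\tilde\Omega$. On that set both densities lie in $(0,e^{\tilde\sigma_*}]$, and
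\[
\theta^\sharp>0,\qquad|u^\sharp|\le\max_{\tilde\Lambda}|\tilde u|+o(1).
\]
This proves (d) and (e).
\end{proof}

\section{Proof of the Main Theorem}\label{S:PROOF}

By Lemma~\ref{L:FIRST}, there is a stage $(c_0,W_0,T_0,t_0)$ with $c_0=e^{a\sigma}$ and $\mathcal N(W_0)\le\nu/2$ whose initial data satisfy the required $H^m$ bound. Let $\delta$ be its parameter. We apply Prop.~\ref{P:STEP} repeatedly, with tolerance $\nu_k$ in passing from stage $k$ to stage $k+1$. Denote by $\sigma_*^k$, $\lambda_k$ and $\Omega_k$ the central level, the resonant level and the sublevel sets of stage $k$, and put
\[
U_k=\{(t,x):|x|<2^{-k},\ t>t_k-(T_k-t_k)\}.
\]

We choose $\nu_k\le2^{-k-2}\nu$ with $\lambda_k+\nu_k<0$. For $k\ge1$ we also require
\begin{equation}\label{E:CHOICE}
\lambda_k+\nu_k\le\sigma_*^{k-1}+\nu_{k-1},\qquad\Omega_k(\sigma_*^k+2\nu_k)\subset U_k .
\end{equation}
The first condition can be met by (a). For the second, note that every particle enters $\Omega_k(\sigma_*^k)$ through the level set. Hence (S2) and (c) give $\Omega_k(\sigma_*^k)\subset U_k$. By compactness, this inclusion persists for slightly higher levels.

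By (a), the times $t_k$ increase and the times $T_k$ decrease to a common limit $T$. Moreover $\sigma_*^k\le\sigma_*^0-k\delta$, and so $\lambda_k+\nu_k\to-\infty$.

\medskip\noindent
\textbf{The pressure law.}
By (b), on each half-line $[\sigma,\infty)$ the sequence $c_k$ is eventually constant. Its limit $c$ is a sound law, equal to $e^{a\sigma}$ for $\sigma\ge0$. Also $c(\sigma_*^k-\delta)\le\sum_{j\ge k}\nu_j\to0$. Hence
\[
p(\rho)=\int_0^\rho c(\log\varrho)^2\,d\varrho
\]
is admissible. Since $\rho p''/p'=2(\log c)'$, part (3) of the theorem follows from (b).

\medskip\noindent
\textbf{Smoothness away from $(T,0)$.}
By (e), $\mathcal N(W_k)\le\nu$ for all $k$. In particular all densities are at most $2$, so all characteristic speeds are bounded by $1+2^a$. For $k\ge2$, part (c) and \eqref{E:CHOICE} give
\[
\Omega_k(\lambda_k+\nu_k)\subset\Omega_{k-1}(\sigma_*^{k-1}+2\nu_{k-1})\subset U_{k-1}.
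\]
Thus, outside $U_{k-1}$, the function $W_k$ also solves \eqref{E:SYS} with the law $c_{k+1}$. By Sect.~\ref{SS:SYM}, $W_{k+1}=W_k$ in every backward cone of speed $1+2^a$ that misses $U_{k-1}$.

The sets $U_k\cap\{t\le T\}$ shrink to the point $(T,0)$. Hence, on the complement in $[0,T]\times\R^3$ of any neighborhood of $(T,0)$, the sequence $W_k$ is eventually constant. Its limit is therefore smooth, with positive density, away from $(T,0)$. It solves \eqref{E:EULER} with the pressure law $p$ and with the initial data of $W_0$. Part (2) follows from $\mathcal N(W_k)\le\nu$ and Fatou's lemma.

\medskip\noindent
\textbf{The vacuum.}
Let $(\rho_k,u_k)$ be the density and velocity of stage $k\ge1$. By (c) and (d), on $[0,T]\times\R^3$ we have
\[
|\rho_{k+1}-\rho_k|\le e^{\sigma_*^0-k\delta}+\nu_k,\qquad|u_{k+1}-u_k|\le2\nu_{k-1}+\nu_k .
\]
So $(\rho_k,u_k)$ converges uniformly, and the limit is continuous on $[0,T]\times\R^3$. In stage $k$, the particle at the origin crosses the safe level $\sigma_*^k$ at time $t_k<T$ and cannot cross it again. Therefore $\rho_k(T,0)\le e^{\sigma_*^k}\to0$, and $\rho(T,0)=0$. This completes the proof of Theorem~\ref{T:MAIN}.\hfill$\square$

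\section{Comparison with Plane Symmetry}\label{S:PLANAR}

For contrast, we recall why no admissible pressure law allows vacuum formation for smooth one-dimensional flows. The argument is the maximum principle of Chen \cite{Chen}, written in our notation.

Consider a smooth solution on $[0,T)\times\R$ that is constant outside a compact set, and define $A$ and $B$ as in \eqref{E:AB}. With $k=\frac12(1+c'/c)>0$, a direct computation gives
\[
\pa_-\frac A\rho=kA\Big(\frac B\rho-\frac A\rho\Big),\qquad\pa_+\frac B\rho=kB\Big(\frac A\rho-\frac B\rho\Big).
\]
Let $M\ge0$ bound $A/\rho$ and $B/\rho$ from above at $t=0$. We have $kA>0$ where $A/\rho>M$, and likewise for $B$. Gronwall's inequality for the positive parts of $A/\rho-M$ and $B/\rho-M$ then shows that the bound persists. Since $D(1/\rho)=(A+B)/(2\rho)$, we conclude that
\[
\frac1{\rho(t,x)}\le\max\frac1{\rho(0,\cdot)}+Mt .
\]
By Theorem~\ref{T:MAIN}, no finite bound for $1/\rho$ on bounded time intervals holds in three dimensions for all admissible pressure laws, even for radial $C^\infty$ solutions.

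\end{document}
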